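# On polynomial classes in the Grothendieck ring of stacks and the semi-simplicity of quantum cohomology

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

This note compares two ways in which a smooth projective variety can resemble a union of cells: its class in a Grothendieck ring can be a polynomial in the class of the affine line, and its quantum cohomology can be semi-simple.

Let $Y$ be a connected smooth projective variety, and let $T_0=1,T_1,\dots$ be a homogeneous basis of $H=H^{\rm even}(Y,\mathbb C)$. Write $\tau=\sum\tau_iT_i$, omitting the classes in $H^2$, which the divisor axiom absorbs into the Novikov variables. The big quantum product is defined by
$$(a*b,c)=\sum_d\sum_{n\ge0}\frac{Q^d}{n!}\langle a,b,c,\tau,\dots,\tau\rangle_{0,n+3,d},$$
where $d$ runs over the effective curve classes modulo torsion. For dimension reasons the coefficient of each $Q^d$ is a polynomial in the $\tau_i$. Such series form a domain $\Lambda_Y$. Put
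$$E=c_1(Y)+\sum_i\left(1-\tfrac12\deg T_i\right)\tau_iT_i,$$
and let $N(Y)$ be the number of distinct eigenvalues of $U_Y=E*$ in an algebraic closure of the fraction field of $\Lambda_Y$. We call $Y$ *semi-simple* if $N(Y)=\dim H$. This is equivalent to the generic semi-simplicity of the algebra $(H,*)$; see [D] and the remark after Lemma 3.

Now let $K_0(\mathrm{Var})$ be the Grothendieck ring of varieties, and let $\mathbb L=[\mathbb A^1]$. There are natural maps
$$K_0(\mathrm{Var})\longrightarrow \mathcal M=K_0(\mathrm{Var})[\mathbb L^{-1}]\longrightarrow K_0(\mathrm{Stck})\longrightarrow\widehat{\mathcal M}.$$
The Grothendieck ring of stacks $K_0(\mathrm{Stck})$ is obtained from $\mathcal M$ by inverting all $\mathbb L^i-1$ [E], and $\widehat{\mathcal M}$ is the dimensional completion [DL]. Hall algebra computations take place in $K_0(\mathrm{Stck})$, motivic integrals take values in $\widehat{\mathcal M}$, and the answer is often a polynomial in $\mathbb L$. On the other hand, the blow-up formula for quantum cohomology shows that $Y$ is semi-simple if $[Y]$ is a polynomial in $\mathbb L$ already in $\mathcal M$ (see Lemma 2). This leads to the following case of the injectivity problem for these maps, raised in [DL] and [E].

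**QUESTION.** *Let $Y$ be a smooth projective variety whose class in $K_0(\mathrm{Stck})$ is a polynomial in $\mathbb L$. Is the same true in $\mathcal M$? Is $Y$ at least semi-simple?*

Both parts have a negative answer.

**THEOREM 1.** *There is a smooth projective threefold $X$, birational to the affine hypersurface*
$$y^2-(t^2-4)z^2=ts^3-3s^2-t^2+4,$$
*with the following properties.*

*(a) In $K_0(\mathrm{Var})$,*
$$\mathbb L(\mathbb L-1)^3(\mathbb L+1)^2\bigl([X]-1-11\mathbb L-11\mathbb L^2-\mathbb L^3\bigr)=0 .$$

*(b) The operator $U_X$, of size $24$, has an eigenvalue of multiplicity at least $12$. In particular $X$ is not semi-simple.*

*(c) No non-zero integer multiple of $[X]$ lies in $\mathbb Z[\mathbb L]+(\mathbb L-1)K_0(\mathrm{Var})$. In particular $[X]$ is not a polynomial in $\mathbb L$ in $\mathcal M\otimes\mathbb Q$.*

Thus $X$ has the same class in $K_0(\mathrm{Stck})$ and in $\widehat{\mathcal M}$ as the blow-up of $\mathbb P^3$ at ten points, which is semi-simple [Ba]. The answer to the Question is also negative for $X\times\mathbb P^n$, and for the blow-up of $\mathbb P^7$ along $X$, which is rational.

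Borisov [Bo] showed that $\mathbb L$ is a zero divisor, so the first map above is not injective. Becerra and Lupercio [BL] recently constructed torsion classes, which stay non-zero in $\widehat{\mathcal M}$. Lin, Zhang and Zhang [LZZ] found a fourfold whose class is not a polynomial because of its Brauer group, and announced that it is semi-simple.

The usual invariants do not detect (c). The Hodge structure of $X$ is of Tate type, and its Albanese variety and intermediate Jacobian vanish. Moreover $X$ is stably rational, because its generic fibre over the $t$-line is birational to one of the Châtelet surfaces of [BCSS]. We detect (c) by counting eigenvalues. The use of the generic spectrum of $E*$ as an invariant which is additive under blow-ups is due to Katzarkov, Kontsevich, Pantev and Yu [KKPY].

The relation (a) comes from an identity for Châtelet surfaces, proved in section 1. Section 2 contains two general facts about the eigenvalues of $E*$. In section 3 we construct $X$ and study its quantum product. Outside section 1, all varieties are complex.

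## 1. An algebraic lemma

Let $k$ be a field of characteristic zero. Let $P(s)=(s-\varphi_1)(s-\varphi_2)(s-\varphi_3)\in k[s]$ be a cubic whose splitting field $K_6$ has Galois group $G=S_3$. Let $K_2=k(\sqrt a)$ be its quadratic subfield, and let $K_3=k(\varphi_1)$. We write $[K_j]$ for the class of $\operatorname{Spec}K_j$ in $K_0(\mathrm{Var}_k)$.

Let $\mathcal A$ be the $\mathbb Z[\mathbb L]$-span of $1,[K_2],[K_3],[K_6]$. It is a subring, and the span $\mathcal I$ of the last three classes is an ideal of $\mathcal A$.

**LEMMA 1.** *Let $W$ be the affine surface $y^2-az^2=P(s)$. Then*
$$\mathbb L(\mathbb L-1)^3(\mathbb L+1)^2\,[W]\in\mathcal A .$$

*Proof.* We compute in two ways the class of the intersection of two quadrics which appears in the descent on $W$ ([CSS], [BCSS]).

A $k$-variety will be described by equations over $K_6$ and a semilinear action of $G$. We use variables $x_i,y_i$ for $0\le i\le3$. An element of $G$ permutes the indices $1,2,3$ and fixes the index $0$. It also interchanges the letters $x$ and $y$ when it is odd. The variables $s,u$ are invariant. Thus $W=\{x_0y_0=P(s)\}$.

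*Some classes in $\mathcal A$.* By Hilbert's Theorem 90, an affine space with a semilinear action that is linear in the coordinates descends to an affine space. Suppose a subgroup of $G$ permutes the coordinates. Stratifying by coordinate tori and using induction on the dimension, we see that every stable union of coordinate tori gives a $k$-variety with class in $\mathcal A$. Put
$$C=\{x_0y_0=0\},\quad T=\{x_0y_0\ne0\},\quad R_1=\{x_0y_0=1\},\quad R_3=\{x_iy_i=1,\ i=1,2,3\}.$$
Then
$$[C]=1+(\mathbb L-1)[K_2],\qquad [T]=\mathbb L^2-[C],\qquad [R_1]=\mathbb L+1-[K_2].$$

The torus $R_3$ is open in a form of $(\mathbb P^1)^3$. The action is linear in the coordinates $(x_i+1)/(x_i-1)$, so this form has class $\mathbb L^3+(\mathbb L^2+\mathbb L)[K_3]+1$. The six boundary divisors are permuted simply transitively. Hence the boundary is made of split tori over $K_6$, copies of $R_1$ over $K_3$, and points with residue field $K_2$ or $K_6$. Its class lies in $\mathcal I$. Therefore, in $\mathcal A$,
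$$[T]\equiv\mathbb L^2-1,\qquad [R_1]\equiv\mathbb L+1,\qquad [R_3]\equiv\mathbb L^3+1\pmod{\mathcal I}.\tag1$$

Over $K_2$ the variables $x_0,y_0$ are ordinary coordinates, so $[K_2][W]=(\mathbb L^2-\mathbb L)[K_2]+\mathbb L[K_6]$. Over $K_3$, put $x=x_0/(s-\varphi_2)$ and $y=y_0/(s-\varphi_3)$. This identifies the part of $W$ where $s\ne\varphi_2,\varphi_3$ with the part of a plane where $xy\ne\varphi_2-\varphi_1,\varphi_3-\varphi_1$. The two complements have classes $(2\mathbb L-1)[K_6]$ and $(\mathbb L-1)[K_6]$. Thus $[K_3][W]=\mathbb L^2[K_3]+\mathbb L[K_6]$. Since $[K_6]=[K_2][K_3]$, we obtain
$$\mathcal I\cdot[W]\subset\mathcal A.\tag2$$

Now let $V\subset\mathbb A^8$ be defined by the condition that $x_iy_i+\varphi_ix_0y_0$ has the same value $u$ for $i=1,2,3$.

*First computation.* Let $B$ be a $k$-variety, with units $c_1,c_2,c_3$ on $B_{K_6}$ permuted by $G$. Then
$$V_3=\{x_iy_i=c_i,\ i=1,2,3\},\qquad V_1=\{x_0y_0=c_1c_2c_3\}$$
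are torsors over $B$ under $R_3$ and $R_1$. There are $B$-morphisms in both directions, namely
$$(x_0,y_0)=(x_1x_2x_3,\ y_1y_2y_3)\qquad\text{and}\qquad (x_i,y_i)=(x_0/c_{i+1},\ y_0/c_{i-1}),$$
with the indices $1,2,3$ read cyclically. The second is equivariant because an odd permutation reverses the cyclic order. So each torsor becomes trivial over the other, and
$$R_1\times V_3\cong V_1\times_BV_3\cong R_3\times V_1.\tag3$$

Dividing $x_i$ by $x_0$ and $y_i$ by $y_0$ shows that the part $x_0y_0\neq0$ of $V$ is $T\times V'$, where $V'=\{x_iy_i=s-\varphi_i,\ i=1,2,3\}$. Over $P(s)=0$, the varieties $V'$ and $W$ have classes $[K_3][C][T]$ and $[K_3][C]$. Over $P(s)\ne0$ we apply (3) with $c_i=s-\varphi_i$. This gives $[R_1][V']-[R_3][W]\in\mathcal A$.

The part $x_0y_0=0$ of $V$ is $C\times V''$, where $V''=\{x_iy_i=u,\ i=1,2,3\}$. The locus $u=0$ in $V''$ is a union of coordinate tori. By (3), the product of $R_1$ with the locus $u\neq0$ is $R_3\times\{x_0y_0=u^3\ne0\}\cong R_3\times T$. Hence $[R_1][V'']\in\mathcal A$, and
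$$[R_1][V]-[R_3][T][W]\in\mathcal A.\tag4$$

*Second computation.* The sum $\sum_i\varphi_i^j/P'(\varphi_i)$ equals $0,0,1$ for $j=0,1,2$. Therefore $V$ is the base locus of the pencil
$$q_s=\sum_{i=1}^3\frac{s-\varphi_i}{P'(\varphi_i)}x_iy_i-x_0y_0,\qquad q_\infty=\sum_{i=1}^3\frac{x_iy_i}{P'(\varphi_i)} .$$
The total space $J\subset\mathbb P^1\times\mathbb A^8$ of the pencil has class $\mathbb L^8+\mathbb L[V]$. We evaluate $[J]$ by hyperbolic reduction, as in [KS].

Substitute $x_i=\sum_{j=0}^2\alpha_j\varphi_i^j$ and $y_i=\sum_{j=0}^2\beta_j\varphi_i^j$ for $i=1,2,3$. Even permutations fix $\alpha_j$ and $\beta_j$, and odd ones interchange them. The sum in $q_s$ becomes $\sum m_{j+l}\alpha_j\beta_l$ with $m_j\in k[s]$. Here $m_0=0$, $m_1=-1$ and
$$\det(m_{j+l})=P(s)\,\frac{\prod_{i<j}(\varphi_i-\varphi_j)^2}{\prod_iP'(\varphi_i)}=-P(s).$$
Apply the same linear change over $k[s]$ to the $\alpha_j$ and to the $\beta_j$, so as to split off the upper left $2\times2$ block. We get
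$$q_s=\alpha_0\beta_1+\alpha_1\beta_0+P(s)\alpha_2\beta_2-x_0y_0 .$$
For $q_\infty$ we have $m_0=m_1=0$ and $m_2=1$, and it takes the form $\alpha_0\beta_1+\alpha_1\beta_0+\alpha_2\beta_2$.

Let $h$ be a function on a $k$-variety $M$. Projecting to the $(\alpha_0,\beta_0)$-plane, we see that the hypersurface $\alpha_0\beta_1+\alpha_1\beta_0+h=0$ in $\mathbb A^4\times M$ has class
$$(\mathbb L^2-1)\mathbb L[M]+\mathbb L^2[\{h=0\}].$$
So the fibre of $J$ over $\infty$ has class in $\mathcal A$. The variety $\{P(s)\alpha_2\beta_2=x_0y_0\}$ is the union of $T\times W$, where $\alpha_2\beta_2\ne0$, and of $\mathbb A^1\times C\times C$. Consequently
$$\mathbb L[V]-\mathbb L^2[T][W]\in\mathcal A.\tag5$$

Eliminating $[V]$ between (4) and (5), we find
$$\mathbb L[T]\bigl([R_3]-\mathbb L[R_1]\bigr)[W]\in\mathcal A .$$
By (1), the coefficient of $[W]$ is congruent modulo $\mathcal I$ to
$$\mathbb L(\mathbb L^2-1)(\mathbb L^3-\mathbb L^2-\mathbb L+1)=\mathbb L(\mathbb L-1)^3(\mathbb L+1)^2 .$$
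The lemma now follows from (2). $\square$

## 2. Counting eigenvalues

The next lemma is a numerical form of the additivity used in [KKPY]. We deduce it from the decomposition theorems of Iritani and of Iritani–Koto.

**LEMMA 2.** *The function $N$ extends to a group homomorphism $K_0(\mathrm{Var})\to\mathbb Z$ which vanishes on the ideal $(\mathbb L-1)$.*

*Proof.* We treat two situations together, with $r\ge2$.

* $Y$ is the blow-up of $Y_1$ along a smooth connected subvariety $Z$ of codimension $r$, and $Y_2=\dots=Y_r=Z$.
* $Y$ is the projectivization of a vector bundle of rank $r$ on $Z$, and $Y_1=\dots=Y_r=Z$.

Let $\iota:Y_j\to Y_1$ be the inclusion or the identity, and let $Q$ be the Novikov variable of $Y_1$. In this proof we restore the $H^2$-component $\tau_{(2)}$ of the parameter. The entries of $U_{Y_j}$ are then series in the Novikov variables of $Y_j$. Their coefficients have the form $e^{\tau_{(2)}\cdot d}f_d$, with $f_d$ a polynomial in the other parameters.

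We use the following consequence of [I, Theorem 1.1, Corollary 1.2] and [IK, Theorem 1.7]. There is a variable $\mathfrak q$ of positive degree such that, with $\Omega=\mathbb C[\mathfrak q^{\pm1}][[Q]]$:

* The Novikov monomials of $Y$ are sent to distinct monomials of $\Omega$. The monomial of a class $d$ on $Y_j$ is sent to $Q^{\iota_*d}$ times a power of $\mathfrak q$.
* There is a homogeneous formal change of variables $\tau\mapsto(\tau^1,\dots,\tau^r)$ over $\Omega$, from the cohomology of $Y$ to the sum of those of the $Y_j$, with invertible Jacobian.
* The operator $U_Y(\tau)$ is conjugate over $\Omega[[\tau]]$ to $\bigoplus_jU_{Y_j}(\tau^j)$.

The last statement is obtained by setting $z=0$ in their isomorphisms of quantum $D$-modules. All the maps preserve parity, so we have discarded the odd classes. We have also identified curve classes which differ by torsion.

We claim that substitution of $\tau^j$ defines an injection $\Lambda_{Y_j}\to\Omega[[\tau]]$. By homogeneity, $\tau^j_{(2)}$ is a complex constant at $Q=\tau=0$. Only finitely many effective classes $d$ have a given image $\iota_*d$. So the substitution is well defined. Take the components of $\zeta^j=\tau^j-\tau^j(0)$, $1\le j\le r$, as coordinates. In a non-zero series, consider the classes $d$ with $f_d\ne0$ for which $\iota_*d$ has least degree with respect to an ample class. They contribute, in that degree, a finite sum of terms
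$$(\text{unit of }\mathbb C[\mathfrak q^{\pm1}])\cdot Q^{\iota_*d}\,e^{\zeta^j_{(2)}\cdot d}\cdot(\text{a translate of }f_d).$$
This sum is non-zero, since distinct exponentials are linearly independent over polynomials. The claim follows.

Thus $U_{Y_j}(\tau^j)$ has exactly $N(Y_j)$ distinct eigenvalues. Extend the derivation $\partial/\partial\zeta^j_0$ to the algebraic closure. It takes the value $1$ on these eigenvalues and the value $0$ on those of the other summands. So different summands have no eigenvalue in common, and $N(Y)=\sum_jN(Y_j)$.

Extend $N$ additively to disjoint unions. For a blow-up with exceptional divisor $D$, the two cases together give $N(Y)-N(D)=N(Y_1)-N(Z)$. By Bittner's theorem [Bi], these relations among smooth projective varieties present $K_0(\mathrm{Var})$. Finally, $N(Z\times\mathbb P^1)=2N(Z)$ gives $N(\mathbb L[Z])=N([Z])$. $\square$

For $a\in H$ we define a derivation $\partial_a$ of $\Lambda_Y$, linear in $a$. If $T_i\notin H^2$, then $\partial_{T_i}=\partial/\partial\tau_i$. If $a\in H^2$, then $\partial_aQ^d=(a\cdot d)Q^d$. Let $R$ be any ring which contains the structure constants and the $\tau_i$, and on which these derivations act. We extend $a\mapsto\partial_a$ linearly to $H\otimes R$, and write $\operatorname{tr}(b)$ for the trace of $b*$.

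**LEMMA 3.** *Let $e\in H\otimes R$ be an idempotent, and put $\sigma_m=\operatorname{tr}(e*E^{*m})$. Then*
$$\partial_a\sigma_m=m\operatorname{tr}\bigl(a*e*E^{*(m-1)}\bigr)\qquad(m\ge1).$$

*Proof.* Write $U=E*$, $A=a*$ and $\Pi=e*$. Flatness of the quantum connection [D] gives $\partial_aU=A+[A,\mu]$, where $\mu$ is the grading operator. The operator $\partial_a\Pi$ is off-diagonal with respect to $\Pi$, so $\operatorname{tr}((\partial_a\Pi)U^m)=0$. Since $\Pi U^{m-1}$ commutes with $A$, we also have $\operatorname{tr}(\Pi U^{m-1}[A,\mu])=0$. The formula follows. $\square$

Suppose that the algebra is semi-simple over the algebraic closure, with primitive idempotents $e_i$ and $E=\sum u_ie_i$. Lemma 3 gives $\partial_{e_i}u_j=\delta_{ij}$, so the $u_i$ are distinct. Conversely, if the eigenvalues are distinct, then $E$ generates the algebra and the algebra is reduced. This is the equivalence mentioned in the introduction.

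## 3. The computations

We begin with the construction of $X$. Let $S_3$ act on $K_6=\mathbb C(r)$ by $r\mapsto e^{2\pi i/3}r$ and $r\mapsto1/r$. Put
$$u=r+r^{-1},\qquad t=u^3-3u=r^3+r^{-3}.$$
Then $k=\mathbb C(t)$, $K_3=\mathbb C(u)$ and $K_2=k(\sqrt{t^2-4})$. The function $u-u^{-1}$ generates $K_3$ over $k$, and it is a root in $s$ of
$$g(t,s)=ts^3-3s^2-t^2+4 .$$
We take $P=g/t$. The identity $(r^3+i)(r^{-3}+i)=it$ shows that $t$ is a norm from $K_2$. Hence the surface $W$ of Lemma 1 is $y^2-(t^2-4)z^2=g$.

Consider the quaternion class $\alpha=(t^2-4,g)$ over the function field of $\mathbb P^1_t\times\mathbb P^1_s$. Put
$$\Gamma=\{g=0\},\qquad\Sigma=\{s=\infty\},\qquad\Phi_\pm=\{t=\pm2\}.$$
The curve $\Gamma$ is birationally parametrized by $u\mapsto(u^3-3u,\ u-u^{-1})$. It has bidegree $(2,3)$, hence arithmetic genus $2$. Each of the points $\pm(\sqrt2,\sqrt2)$ has two preimages, so these points are nodes and $\Gamma$ has no other singularity. We have
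$$t^2-4=(u^2-4)(u^2-1)^2,\qquad g(\pm2,s)=s^2(\pm2s-3).$$
So $\alpha$ is ramified exactly along $\Delta_0=\Gamma+\Sigma+\Phi_++\Phi_-$, which has bidegree $(4,4)$. Modulo squares, its residues are $u^2-4$ on $\Gamma$, $t^2-4$ on $\Sigma$, and $\pm2s-3$ on $\Phi_\pm$.

The singular points of $\Delta_0$ are of three kinds:

* the four nodes $\pm(2,3/2)$ and $(\pm2,\infty)$, where the double covers defined by the residues are branched on both branches;
* the four nodes $\pm(\sqrt2,\sqrt2)$, $(0,\infty)$ and $(\infty,\infty)$, where they are unbranched;
* the two tacnodes $(\pm2,0)$, where they are unbranched.

Blow up each point of the second kind once, and resolve each tacnode by two blow-ups. Call the resulting surface $S$, and let $\Delta$ be the strict transform of $\Delta_0$. Each of the eight centres is a double point of the curve. Therefore
$$\dim H^*(S)=12,\qquad \Delta\sim-2K_S .\tag6$$

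By the reciprocity law of [AM], an even number of residues are branched at any point of $S$. The residue along an exceptional curve can therefore be branched only where that curve meets another exceptional curve. There is at most one such point, so the residue is trivial. Hence $\alpha$ is ramified on $S$ exactly along $\Delta$. This curve is a cycle of four smooth rational curves. The residues define a double cover $\widetilde\Delta\to\Delta$ which, over each component, is a rational curve branched at the two nodes.

We now use the existence theorem for standard conic bundles ([AM], [S, §5]; see also [P, §3]). Take a normal crossing curve on a smooth rational surface, with a double cover which is non-trivial on each component and is branched exactly at the nodes, on both branches. The theorem gives a flat conic bundle with smooth projective total space and relative Picard number one, having these data as its discriminant and its curve of lines.

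Let $\pi:X\to S$ be such a conic bundle for $\widetilde\Delta\to\Delta$. Its generic fibre has the same residues as $\alpha$. Since $\operatorname{Br}(S)=0$, its class is $\alpha$. So $X$ is birational to the hypersurface in Theorem 1, and its Picard number is $11$.

Next we compute the class of $X$. Put $p=\mathbb L(\mathbb L-1)^3(\mathbb L+1)^2$. The relation in Lemma 1 spreads out over a dense open subset $B$ of the $t$-line, which we may take disjoint from $\{0,\pm2,\pm\sqrt2\}$. Let $W_B$ be the hypersurface $y^2-(t^2-4)z^2=g$ over $B$, and let $B_j$ be the normalization of $B$ in $K_j$. The curves $B_j$ are rational. Forgetting the map to $B$, we get $p\,[W_B]\in\mathbb Z[\mathbb L]$ in $K_0(\mathrm{Var})$.

Let $S^\circ=(B\times\mathbb A^1)\setminus\Gamma$. Over $S^\circ$, both $X$ and the fibrewise projective closure of $W_B$ are smooth conic bundles with Brauer class $\alpha$. Their fibres over every scheme point are isomorphic, so they have the same class by noetherian induction. The points at infinity have class $\mathbb L[B_2]-[B_6]$. The part of $W_B$ over $\Gamma$ has class $[B_3]+(\mathbb L-1)[B_6]$.

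The complement $S\setminus S^\circ$ is a union of rational curves. Over a curve not in $\Delta$, the map $\pi$ is generically a trivial $\mathbb P^1$-bundle by Tsen's theorem. Over the smooth part $\Delta'$ of $\Delta$, the class of $\pi^{-1}(\Delta')$ is $\mathbb L[\widetilde\Delta']+[\Delta']$. All these classes lie in $\mathbb Z[\mathbb L]$, as do those of the finitely many remaining fibres. Hence $p\,[X]\in\mathbb Z[\mathbb L]$.

Taking Hodge–Deligne polynomials, we see that $h^{i,j}(X)=0$ for $i\ne j$, so that $b_2(X)=11$. The Hodge–Deligne polynomial is injective on $\mathbb Z[\mathbb L]$, and therefore
$$p\,\bigl([X]-1-11\mathbb L-11\mathbb L^2-\mathbb L^3\bigr)=0 .\tag7$$

We turn to the quantum product of $X$. Regard $H^*(S)$ as a subring of $H=H^*(X)$. Let $f$ be the class of a fibre, and put $\xi=-K_{X/S}$. Since $\pi_*\xi=2$ and $\dim H=24$, we have $H=H^*(S)\oplus\xi H^*(S)$. Choose a basis $\gamma_1,\dots,\gamma_{10}$ of $H^2(S)$, put $\gamma_{11}=f$, and write
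$$\tau=\tau_0+vf+\sum_{j=1}^{11}w_j\,\xi\gamma_j,\qquad Q^d=Q^\beta q^n\quad(\beta=\pi_*d,\ n=\xi\cdot d).$$

Let $R_0=\mathbb C[q^{\pm1},\tau_0,v]$. Let $R$ be the domain of series $\sum_\beta Q^\beta r_\beta$, where $\beta$ runs over the effective classes on $S$ and $r_\beta\in R_0[[w]]$.

The structure constants lie in $R$. Indeed, the image in $S$ of a stable map with $\pi_*d=\beta$ is a point or lies in a member of $|\beta|$. Such a map cannot meet more than $\max(1,\dim|\beta|)$ general fibres, so the exponent of $v$ is bounded in terms of $\beta$. For each structure constant, the dimension axiom then determines $n$ from $\beta$ and the exponents of $v$ and $w$. We may therefore count eigenvalues over $R$.

First consider the product over $R_0$, obtained by keeping only $\beta=0$ and setting $w=0$. For a vertical class $d\ne0$, all the maps $\pi\circ\mathrm{ev}_i$ coincide. An insertion from $H^*(S)$ can thus be moved to another marked point, leaving the insertion $1$, and the invariant vanishes. So this product does not depend on $v$, and multiplication by $H^*(S)$ is the cup product. It remains to find $\xi*\xi$.

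Let $D$ be a general very ample curve in $S$. The surface $\pi^{-1}(D)$ has $\Delta\cdot D$ singular fibres, so $\xi^2\cdot D=-\Delta\cdot D$. Thus $\xi^2=-\frac12\Delta\xi+cf$ for some rational number $c$. Only $n=1$ and $n=2$ give quantum corrections. There are $2\Delta\cdot D$ lines in the fibres over $D$, each with normal bundle $\mathcal O\oplus\mathcal O(-1)$. Through a general point of $X$ there is one fibre, with trivial normal bundle. Hence
$$\langle\xi,\xi,\xi D\rangle_{n=1}=2\Delta\cdot D,\qquad\langle\xi,\xi,\xi f\rangle_{n=2}=8,$$
and
$$\xi*\xi=-\tfrac12\Delta\xi+cf+q\Delta+4q^2 .$$
Equivalently, $(\xi-\xi_+)*(\xi-\xi_-)=0$, where
$$\xi_+=2q+\frac{c}{4q}f,\qquad \xi_-=-2q-\frac12\Delta-\frac{c}{4q}f .$$

The difference $\xi_+-\xi_-$ is invertible, so $H\otimes R_0$ is a product of two algebras of rank $12$. Idempotents lift from $R_0$ to $R_0[[w]]$ and then to $R$, by completeness. We obtain a decomposition of algebras
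$$H\otimes R=H_+\oplus H_- ,$$
in which $H_+$ reduces to the ideal generated by $\xi-\xi_-$. Over $R_0$ we have $E=\tau_0+\xi-K_S-vf$. By (6), this can be written as
$$E=(\xi-\xi_-)+(\tau_0-2q)-\Bigl(v+\frac c{4q}\Bigr)f .\tag8$$

The next lemma says that the horizontal curves do not split the eigenvalue on $H_-$. It is an analogue of the observation in [KKPY] that a nef canonical class forces a single eigenvalue, with $K_S+\frac12\Delta$ in place of the canonical class.

**LEMMA 4.** *The operator $E*$ has only one eigenvalue on $H_-$.*

*Proof.* Let $e$ be the unit of $H_-$. Put $\lambda=\frac1{12}\operatorname{tr}(e*E)$ and
$$\phi_m=\operatorname{tr}\bigl(e*(E-\lambda)^{*m}\bigr)\in R .$$
It suffices to show that $\phi_m=0$ for every $m\ge1$. In the notation of Lemma 3, $\phi_m=\sum_j\binom mj\sigma_j(-\sigma_1/12)^{m-j}$. That lemma gives
$$\partial_a\phi_m=0\ \ (a\in H_+),\qquad \partial\phi_m/\partial\tau_0=0,\qquad\partial_E\phi_m=m\phi_m .\tag9$$

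Suppose $\phi_m\ne0$. Let $\psi=Q^\beta r_\beta$ be a non-zero term of $\phi_m$ for which $\beta$ has least degree with respect to an ample class on $S$. Then $\psi$ satisfies the equations (9), with $a$ and $E$ replaced by their parts of class $\beta=0$. Let $\psi_l$ be the non-zero homogeneous part of $\psi$ of lowest degree $l$ in $w$.

Choose $a\in H_+$ reducing to $(\xi-\xi_-)\gamma_j$. The corresponding derivation is
$$\frac{\partial}{\partial w_j}-\partial_{\xi_-\gamma_j}+(\text{derivations with coefficients in the ideal }(w)).$$
Since $\xi_-\gamma_j\in H^*(S)\otimes R_0$, only the first term lowers the degree in $w$. Hence $\partial\psi_l/\partial w_j=0$ for all $j$, and $l=0$.

Now choose $a\in H_+$ reducing to $\xi-\xi_-$, and set $w=0$ in the equation $\partial_{E-a}\psi=m\psi$. By (8) and (9),
$$m\psi_0=-\Bigl(v+\frac c{4q}\Bigr)\frac{\partial\psi_0}{\partial v}.$$
But $\psi_0$ is a non-zero polynomial in $v$. Comparing leading coefficients gives $m=-\deg_v\psi_0\le0$, a contradiction. $\square$

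We can now conclude.

*Proof of Theorem 1.* Part (a) is (7). Part (b) follows from Lemma 4, since $H_-$ has rank $12$. It gives
$$N(X)\le13<24=\chi(X).$$
By Lemma 2, $\chi-N$ is a group homomorphism from $K_0(\mathrm{Var})$ to $\mathbb Z$ which vanishes on $\mathbb Z[\mathbb L]+(\mathbb L-1)K_0(\mathrm{Var})$. It is unchanged by multiplication by $\mathbb L$, so it extends to $\mathcal M\otimes\mathbb Q$. Its value on $[X]$ is positive, and this proves (c). $\square$

The other two examples mentioned after Theorem 1 have classes $[X][\mathbb P^n]$ and $[\mathbb P^7]+(\mathbb L+\mathbb L^2+\mathbb L^3)[X]$. These are polynomials in $K_0(\mathrm{Stck})$ by (a), and $\chi-N$ is positive on both.
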